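# The Martin boundary of unimodular hyperbolic triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Angel, Hutchcroft, Nachmias and Ray conjectured that the circle packing of a unimodular hyperbolic triangulation with finite expected degree realises its Martin compactification. We prove this when $\mathbb E[\deg\rho;\ \deg\rho>k]=o(1/\log k)$, and give a counterexample with $O(1/\log k)$. Assuming only finite expected degree, we show that the identification holds outside a countable set of boundary points and that the circle is the Poisson boundary. The latter was known under a second moment assumption. The main tools are versions, for unbounded degrees, of Chelkak's factorization of random walk partition functions and of his discrete cross-ratios.

## 1. Introduction

A *plane triangulation* is an infinite, locally finite, simple, one-ended planar triangulation $G=(V,E)$. It is *CP hyperbolic* if it has a circle packing $(D_v)_{v\in V}$ whose carrier is the unit disc $\mathbb D$. Let $z(v)$ be the hyperbolic centre of $D_v$. This embedding defines a compactification $V\cup\partial\mathbb D$, and we write $y\to\xi$ for $z(y)\to\xi$.

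### Previous results

For CP hyperbolic triangulations of **bounded degree**, Benjamini and Schramm [BS] proved that the random walk converges to a point of $\partial\mathbb D$. Angel, Barlow, Gurel-Gurevich and Nachmias [ABGN] proved that $\partial\mathbb D$ is both the Poisson and the Martin boundary. Hutchcroft and Peres [HP] transferred the Martin boundary result to square tilings, again with bounded degrees.

The natural random examples have unbounded degrees. For **unimodular** CP hyperbolic triangulations with $\mathbb E[\deg^2\rho]<\infty$, Angel, Hutchcroft, Nachmias and Ray [AHNR, Theorem 1.3] proved that the walk converges, that its exit measure is non-atomic with full support, and that $\partial\mathbb D$ is the Poisson boundary.

In their closing list of open problems they conjectured that, if $\mathbb E[\deg\rho]<\infty$, each point of the circle carries a unique normalised positive harmonic function and $V\cup\partial\mathbb D$ is the Martin compactification. They also asked whether the second moment assumption can be reduced. To my knowledge the conjecture was open under every tail assumption short of bounded degree.

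### New results

We allow conductances $c(e)\ge1$ and put $c(v)=\sum_{u\sim v}c(uv)$. Simple random walk is the case $c(e)\equiv1$, where $c(v)=\deg v$. Let $(X_n)$ be the walk, and let
$$g(x,y)=\frac1{c(y)}\sum_{n\ge0}p_n(x,y),\qquad K_y(x)=\frac{g(x,y)}{g(o,y)}$$
be the symmetric Green function and the Martin kernel. Here $o$ is an arbitrary base vertex. A function $h$ is *normalised* if $h(o)=1$.

**Theorem A.** *Let $(G,c,\rho)$ be a unimodular random CP hyperbolic plane triangulation with $\mathbb E[c(\rho)]<\infty$. Almost surely:*

1. *$\sum_{uv\in E}c(uv)|z(u)-z(v)|^2<\infty$.*
2. *The walk converges to a point of $\partial\mathbb D$ whose law has no atoms and has full support.*
3. *For every $o\in V$ and $\varepsilon>0$ there is $C<\infty$ such that*
$$\frac{g(x,o)g(o,y)}{g(o,o)}\le g(x,y)\le C\,g(x,o)g(o,y)\quad\text{whenever }|z(x)-z(y)|\ge\varepsilon .$$
4. *The identity of $V$ extends to a continuous surjection $\pi$ from the Martin compactification onto $V\cup\partial\mathbb D$. All but countably many fibres of $\pi$ are single points.*
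5. *$\partial\mathbb D$ is the Poisson boundary. Every continuous function on $\partial\mathbb D$ extends continuously to a harmonic function on $V$.*

**Theorem B.** *Suppose in addition that*
$$\mathbb E[c(\rho);\ c(\rho)>k]=o(1/\log k)\qquad(k\to\infty),\tag{1.1}$$
*as is the case if $\mathbb E[c(\rho)\log c(\rho)]<\infty$. Then almost surely $\pi$ is a homeomorphism. For every $\xi\in\partial\mathbb D$ the limit $h_\xi=\lim_{y\to\xi}K_y$ exists and is minimal. It is the only normalised positive harmonic function that tends to $0$ at every point of $\partial\mathbb D\setminus\{\xi\}$. Every positive harmonic function equals $\int h_\xi\,d\mu(\xi)$ for a unique finite measure $\mu$ on $\partial\mathbb D$.*

**Theorem C.** *There is a unimodular random CP hyperbolic plane triangulation with unit conductances, $\mathbb E[\deg\rho]<\infty$ and*
$$\mathbb E[\deg\rho;\ \deg\rho>k]=O(1/\log k),$$
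*for which almost surely some fibre of $\pi$ contains two distinct minimal harmonic functions.*

So the conjecture is false under a first moment alone, it is true under (1.1), and the $o$ in (1.1) cannot be replaced by $O$. Theorem B covers every triangulation in [AHNR, Theorem 1.3], including the hyperbolic Poisson–Delaunay triangulation.

### Method

Two ideas come from Chelkak's toolbox for finite domains of bounded geometry [Ch]. The first is that a two-point partition function factorizes through any inner point from which the two points look separated [Ch, Propositions 3.1 and 3.3]. The second is that ratios of partition functions are monotone along the boundary, which yields well-behaved cross-ratios [Ch, Section 4].

Our factorization constant is finite, but it depends on the inner point. So it gives no direct information about boundary points that are approached only through ever worse vertices. We handle these with cross-ratios. A nontrivial fibre of $\pi$ is a jump of the cross-ratio, and monotonicity bounds the total size of all jumps. Each jump produces level lines in the dual graph. Under (1.1), mass transport forces these lines to revisit vertices with a bounded factorization constant, and this rules out the jump.

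## 2. Background

**Circle packing.** The packing in $\mathbb D$ is unique up to Möbius maps [Sc], and a CP hyperbolic triangulation is transient [HS]. Transience persists for $c\ge1$ by Rayleigh monotonicity.

We draw edges as hyperbolic geodesics, so that $uv\subset D_u\cup D_v$. The triangles then tile $\mathbb D$ in a locally finite way. The discs have finite total area, so for each $\varepsilon>0$ only finitely many edges and triangles have Euclidean diameter above $\varepsilon$. In particular every point of $\partial\mathbb D$ is a limit of vertices.

For $w\in\mathbb D$ put
$$d_w(\zeta,\zeta')=\Big|\frac{\zeta-w}{1-\bar w\zeta}-\frac{\zeta'-w}{1-\bar w\zeta'}\Big|.$$
This metric on $\overline{\mathbb D}$ is bi-Lipschitz equivalent to the Euclidean one. It is unchanged when one automorphism of $\mathbb D$ is applied to $w,\zeta,\zeta'$.

**Unimodularity** is the mass transport principle
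$$\mathbb E\sum_vf(G,\rho,v)=\mathbb E\sum_vf(G,v,\rho)$$
for Borel functions $f\ge0$ of doubly rooted weighted maps [AL]. It implies that whatever holds almost surely at $\rho$ holds almost surely at every vertex. Möbius invariant Borel quantities of the packing may be used in transports [AHNR, Section 3].

**Potential theory.** Write $\mathcal E(f,k)=\sum_{uv\in E}c(uv)\nabla f\,\nabla k$, where $\nabla f=f(u)-f(v)$, and $\mathcal E(f)=\mathcal E(f,f)$. On a transient network, $f(X_n)$ converges almost surely if $\mathcal E(f)<\infty$ [ALP].

For finite $\Lambda\subset V$, let $g_\Lambda$ be the Green function of the walk killed outside $\Lambda$. Then $\mathcal E(g_\Lambda(\cdot,y),f)=f(y)$ for $f$ supported in $\Lambda$. As $\Lambda\uparrow V$, the function $g_\Lambda(\cdot,y)$ increases to $g(\cdot,y)$ and converges to it in energy.

Every superharmonic $f\ge0$ satisfies
$$f(x)\ge P_x(\text{hit }b)f(b)=\frac{g(x,b)}{g(b,b)}f(b),\qquad\text{and}\qquad f(u)\ge \frac{f(v)}{c(u)}\ \text{ for }u\sim v.\tag{2.1}$$

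**Martin theory.** The Martin boundary $\mathcal M$ consists of the pointwise limits of $K_{y_n}$ as $y_n$ leaves every finite set. Its elements are normalised positive harmonic functions. A positive harmonic function is *minimal* if every positive harmonic function below it is a multiple of it. We use the following facts [Wo, Section 24].

* **(M1)** For every normalised minimal $h$ there is an infinite path $(y_n)$ with $K_{y_n}\to h$. Almost every trajectory of the $h$-process is one.
* **(M2)** Every positive harmonic function is $\int h\,d\nu(h)$ for a unique finite measure $\nu$ on the normalised minimal functions.
* **(M3)** $K_{X_n}$ converges almost surely to some $h_\infty\in\mathcal M$. Its law under $P_x$ is $h(x)\,\nu_1(dh)$, where $\nu_1$ represents the constant $1$. Every bounded harmonic function has the form $x\mapsto E_x[\phi(h_\infty)]$ with $\phi$ bounded and Borel.

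## 3. Finite energy and convergence of the walk

**Proof of Theorem A(1).** Let $t_{vx}$ be the tangency point of $D_v$ and $D_x$, and let $dA$ be hyperbolic area. Normalise so that $z(v)=0$ and $t_{vx}=s\in(0,1)$. Then $d_w(0,s)=s(1-|w|^2)/|1-\bar ws|$, and so
$$\int_{\mathbb D\setminus D_v}d_w(z(v),t_{vx})^2\,dA(w)=\int_s^1\frac{8\pi s^2r\,dr}{1-s^2r^2}=4\pi\log(1+s^2)\le4\pi\log2 .$$
Let each vertex $v$ send to each $u\ne v$ the mass
$$\int_{D_u}\sum_{x\sim v}c(vx)\,d_w(z(v),t_{vx})^2\,dA(w).$$
The discs have disjoint interiors, so $v$ sends at most $4\pi\log 2\cdot c(v)$ in total. Hence $\rho$ almost surely receives finite mass. For some $w\in D_\rho$ we therefore have
$$\sum_v\sum_{x\sim v}c(vx)\,d_w(z(v),t_{vx})^2<\infty .$$
The triangle inequality and the equivalence of $d_w$ with the Euclidean metric finish the proof. ∎

**Proof of Theorem A(2).** By [ALP] and transience, $z(X_n)$ converges to a point $\Xi\in\partial\mathbb D$. Let $\omega_v$ be its law under $P_v$. The remaining arguments are adapted from [AHNR]. We include them to show that a first moment suffices.

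*No atoms.* Let $q(v)=\sum_\xi\omega_v(\{\xi\})^2$. Since $v\mapsto\omega_v(\{\xi\})$ is harmonic,
$$\sum_{u\sim\rho}c(u\rho)\big(q(u)-q(\rho)\big)=\sum_\xi\sum_{u\sim\rho}c(u\rho)\big(\omega_u(\{\xi\})-\omega_\rho(\{\xi\})\big)^2 .$$
The left side has mean zero by mass transport. So almost surely $\omega_v(\{\xi\})$ does not depend on $v$, for any $\xi$. By Lévy's 0–1 law it is $0$ or $1$.

Let $\mathcal A$ be the event that there is an atom. On $\mathcal A$, map the packing to the upper half-plane, sending the unique atom to $\infty$. The result is determined up to similarity. Hence the angles of the Euclidean triangles formed by the Euclidean centres are determined by $(G,c)$.

For each corner at $v$, let $v$ send a third of its angle to each vertex of that triangle. Then $v$ sends $2\pi$ and receives $\pi\deg(v)/3$, so $\mathbb E[\deg\rho;\mathcal A]=6\,\mathbb P(\mathcal A)$. In the same transport with hyperbolic triangles, $v$ sends $2\pi$ and receives strictly less than $\pi\deg(v)/3$. Thus $\mathbb P(\mathcal A)=0$.

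*Full support.* The support of $\omega_v$ is infinite and does not depend on $v$. Each complementary arc, together with the geodesic joining its endpoints, bounds an open half-plane. These half-planes are disjoint.

Project each vertex in such a half-plane orthogonally onto the geodesic. Let it send unit mass, shared equally, to the vertices of the smallest closed cell of the triangulation containing its projection. A nondegenerate compact segment of the geodesic meets finitely many cells. Its preimage contains all vertices near some boundary point, hence infinitely many. So some vertex receives infinite mass if the support is not full. By mass transport this has probability zero. ∎

In Sections 4 and 5 we fix a realisation satisfying A(1) and A(2). The arguments there are deterministic.

## 4. Factorization of the Green function

**Lemma 4.1.** *If $f\ge0$ is superharmonic, then $\{g(\cdot,y)>f\}$ is empty, or is connected and contains $y$.*

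*Proof.* Suppose $W$ is a component not containing $y$. Then $k=(g(\cdot,y)-f)\mathbf 1_W$ is nonnegative and subharmonic on $V$. With $P$ the transition operator, $k\le P^nk\le P^ng(\cdot,y)\to0$. This is a contradiction. ∎

**Lemma 4.2.** *$g(o,x)\to0$ as $x$ leaves every finite set.*

*Proof.* This is a length–area argument. Suppose $W=\{g(\cdot,o)>t\}$ is infinite for some $t>0$, and let it accumulate at $\xi\in\partial\mathbb D$. Let $S_r$ be the set of vertices whose discs meet the arc $\{\zeta\in\mathbb D:|\zeta-\xi|=r\}$. For small $r$ this set is infinite. It is connected, because the three discs around an interstice are mutually tangent. By Lemma 4.1 it meets $W$ for all small $r$.

Put $m_f(v)=\max_{u\sim v}|f(u)-f(v)|$, so that $\sum_v m_f(v)^2\le2\mathcal E(f)$. If $f$ has finite support, then $\sup_{S_r}|f|\le\sum_{v\in S_r}m_f(v)$.

Let $N_\delta$ be the set of vertices whose discs meet $\overline B(\xi,2\delta)$, and let $r_v$ denote Euclidean radii. Each such disc contains a disc of radius $\min(r_v,\delta)$ inside $\overline B(\xi,4\delta)$. Hence $\sum_{N_\delta}\min(r_v,\delta)^2\le16\delta^2$, and
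$$\frac1\delta\int_\delta^{2\delta}\sup_{S_r}|f|\,dr\le\frac2\delta\sum_{v\in N_\delta}\min(r_v,\delta)\,m_f(v)\le8\Big(\sum_{v\in N_\delta}m_f(v)^2\Big)^{1/2}.$$
Take $f=g_\Lambda(\cdot,o)$ and let $\Lambda\uparrow V$. For small $\delta$ this gives $t^2\le64\sum_{N_\delta}m_{g(\cdot,o)}(v)^2$. The right side tends to $0$ as $\delta\to0$, since $N_\delta\downarrow\varnothing$. This is a contradiction. ∎

**Lemma 4.3 (Carleson estimate).** *For each $\delta>0$ there is $C$ such that $g(w,y)\le Cg(o,y)$ whenever $|z(w)-z(y)|\ge\delta$.*

*Proof.* We first show that there is $p>0$ such that the walk from $o$ hits any given path with endpoints at least $\delta$ apart with probability at least $p$.

Otherwise there are such paths $\gamma_n$ with $P_o(\text{hit }\gamma_n)\to0$. They leave every compact subset of $\mathbb D$. Along a subsequence, they all cross a fixed sector $\{r\zeta:0<r<1,\ \zeta\in J\}$ from one radial side to the other, where $J$ is a nonempty open arc. On the event $\Xi\in J$ the trajectory eventually stays in the sector, so it meets $\gamma_n$ for all large $n$. By planarity it then shares a vertex with $\gamma_n$. Fatou's lemma gives $\liminf P_o(\text{hit }\gamma_n)\ge\omega_o(J)>0$, a contradiction.

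By Lemma 4.1 there is a path from $w$ to $y$ on which $g(\cdot,y)>g(w,y)/2$. Optional stopping gives $g(o,y)\ge p\,g(w,y)/2$. ∎

**Proof of Theorem A(3).** The lower bound is (2.1). In the rest of the proof, constants $C$ may depend on the network, $o$ and $\varepsilon$, but not on $x$, $y$ or $\Lambda$.

Call an edge $uv$ *long* if $|z(u)-z(v)|>\varepsilon/16$. There are finitely many long edges. By Lemma 4.3 and (2.1),
$$g(w,x)\le Cg(o,x)\quad\text{if }|z(w)-z(x)|\ge\varepsilon/16\text{ or }w\text{ lies on a long edge}.\tag{4.1}$$
The same holds with $y$ in place of $x$.

Define two cutoffs as functions of $r=|z(\cdot)-z(x)|$, interpolating linearly:

* $\chi=1$ for $r\le3\varepsilon/8$, and $\chi=0$ for $r\ge5\varepsilon/8$;
* $\psi_x=0$ for $r\le\varepsilon/8$, and $\psi_x=1$ for $r\ge\varepsilon/4$.

Define $\psi_y$ in the same way around $y$. By A(1), all three have energy at most $C$.

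Let $\Lambda\ni x,y$ be finite, and put $a=g_\Lambda(\cdot,x)$ and $b=g_\Lambda(\cdot,y)$. Expanding each edge term gives
$$\mathcal E(\psi_xa)=\mathcal E(a,\psi_x^2a)+\sum_{uv}c(uv)\,a(u)a(v)(\nabla\psi_x)^2 .$$
The first term on the right is $\psi_x(x)^2a(x)=0$. The bound (4.1) applies at both ends of any edge with $\nabla\psi_x\ne0$. Hence $\mathcal E(\psi_xa)\le Cg(o,x)^2$. Likewise $\mathcal E(\psi_yb)\le Cg(o,y)^2$.

Let $S$ be the set of edges with $\nabla\chi\neq0$. If such an edge is not long, both its ends are at distance at least $5\varepsilon/16$ from $z(x)$ and from $z(y)$, so $\psi_x=\psi_y=1$ there. Using (4.1) for the finitely many long edges, we get
$$\sum_Sc\,(\nabla a)^2\le Cg(o,x)^2,\qquad\sum_Sc\,(\nabla b)^2\le Cg(o,y)^2 .$$
Also $a\le Cg(o,x)$ and $b\le Cg(o,y)$ at the ends of all edges of $S$.

Finally, since $\chi(x)=1$ and $\chi(y)=0$,
$$g_\Lambda(x,y)=\mathcal E(a,\chi b)-\mathcal E(b,\chi a)=\sum_{uv\in S}c(uv)\,\nabla\chi\,\big(b(v)\nabla a-a(v)\nabla b\big).$$
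By Cauchy–Schwarz this is at most $Cg(o,x)g(o,y)$. Let $\Lambda\uparrow V$. ∎

## 5. The fibres of the Martin boundary

Let $M(\xi)$ be the set of limits of $K_{y_n}$ along sequences $y_n\to\xi$. By compactness these sets are nonempty and cover $\mathcal M$. By A(3),
$$h(x)\le C_\varepsilon\, g(o,x)\qquad\text{for }h\in M(\xi)\text{ and }|z(x)-\xi|>\varepsilon.\tag{5.1}$$
By Lemma 4.2, each $h\in M(\xi)$ therefore tends to $0$ at every boundary point other than $\xi$.

A harmonic function tending to $0$ at every boundary point vanishes, by the maximum principle. So the sets $M(\xi)$ are disjoint, and we can define $\pi=\xi$ on $M(\xi)$. If $h_n\in M(\xi_n)$, $h_n\to h$ and $\xi_n\to\xi$, a diagonal argument gives $h\in M(\xi)$. Thus $\pi$ is a continuous surjection extending the identity of $V$.

Let $M_{\min}(\xi)$ be the set of minimal elements of $M(\xi)$.

**Lemma 5.1.** *If a positive harmonic function $f$ tends to $0$ at every point of $\partial\mathbb D\setminus\{\xi\}$, then its representing measure $\nu$ is carried by $M_{\min}(\xi)$.*

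*Proof.* Let $J$ be a closed arc not containing $\xi$, and let $f_J=\int_{\pi^{-1}(J)}h\,d\nu(h)$. By (5.1), $f_J$ tends to $0$ at $\xi$. It tends to $0$ at the other boundary points because $f_J\le f$. So $f_J=0$. ∎

In particular $M_{\min}(\xi)\ne\varnothing$. Call $\xi$ *regular* if $M_{\min}(\xi)$ has a single element $h_\xi$, and *exceptional* otherwise. By Lemma 5.1, $\xi$ is regular exactly when $M(\xi)$ is a single point. In that case $K_y\to h_\xi$ as $y\to\xi$.

The next lemma is our form of the monotonicity in [Ch, Lemma 4.1].

**Lemma 5.2 (no alternation).** *Fix $u,v\in V$ and $s>0$. There are no distinct points $\xi_1,\dots,\xi_4$ in cyclic order and $h_i\in M_{\min}(\xi_i)$ such that $h_i(u)/h_i(v)>s$ for $i=1,3$ and $h_i(u)/h_i(v)<s$ for $i=2,4$.*

*Proof.* The sets $\{y:g(y,u)>sg(y,v)\}$ and $\{y:g(y,u)<sg(y,v)\}$ are disjoint. They are connected by Lemma 4.1. By (M1) and the continuity of $\pi$, the first would contain paths converging to $\xi_1$ and to $\xi_3$, and hence a bi-infinite path joining these points. The second would contain one joining $\xi_2$ to $\xi_4$. Two such paths must meet. ∎

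**Lemma 5.3.** *For an edge $uv$, let $I_\xi$ be the open interval between the infimum and the supremum of $\log(h(u)/h(v))$ over $h\in M_{\min}(\xi)$. Then*
$$\sum_\xi|I_\xi|\le2\log\big(c(u)c(v)\big).$$

*Proof.* By (2.1), every $I_\xi$ lies in $[-\log c(u),\log c(v)]$. It suffices to show that all but finitely many numbers lie in at most two of these intervals.

Fix four distinct boundary points and a minimal function over each. Let $s$ differ from the four corresponding ratios. Suppose $\log s$ lies in $I_\xi$ for three points $\xi$. One of the four fixed points differs from these three. Over each of the three we can choose a minimal function with ratio on either side of $s$. This produces an alternation, contrary to Lemma 5.2. ∎

**Proof of Theorem A(4) and A(5).** Each exceptional point has $I_\xi\neq\varnothing$ for some edge. By Lemma 5.3 there are only countably many, which proves (4).

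We have $\Xi=\pi(h_\infty)$, and $\Xi$ has no atoms. So $\Xi$ is almost surely regular and $h_\infty=h_\Xi$. By (M3), the circle is the Poisson boundary. By (M3) and (5.1),
$$\omega_x(\{\xi:|\xi-z(x)|>\varepsilon\})\le C_\varepsilon\, g(o,x).$$
By Lemma 4.2, $\omega_x\to\delta_\xi$ weakly as $x\to\xi$. Thus $x\mapsto\int\phi\,d\omega_x$ continuously extends any continuous $\phi$ on $\partial\mathbb D$. ∎

### The jump at an exceptional point

Let $\xi$ be exceptional. By Lemma 5.2 with $v=o$, the functions $h_\eta$ converge pointwise as regular points $\eta$ approach $\xi$ from either side. Call the counterclockwise side $+$ and the clockwise side $-$. Denote the limits by $h_\xi^\pm\in M(\xi)$, and put
$$F_\xi=\log(h_\xi^+/h_\xi^-).$$
Changing $o$ changes $F_\xi$ by an additive constant. The increments of $F_\xi$ are logarithms of limiting cross-ratios of $g$.

By Lemma 5.1, the functions $h^\pm_\xi$ are mixtures of elements of $M_{\min}(\xi)$. So Lemma 5.3 gives, for every edge,
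$$\lambda(uv):=\sum_{\xi\text{ exceptional}}|F_\xi(u)-F_\xi(v)|\le2\log\big(c(u)c(v)\big).\tag{5.2}$$

**Lemma 5.4.** *Let $h\in\mathcal M$ and $L>0$. There is an open neighbourhood $\mathcal U$ of $h$, for pointwise convergence, such that $K_y\in\mathcal U$ implies $h(y)>Lg(o,y)$.*

*Proof.* First, $\mathcal E(h)=\infty$. Otherwise
$$E_o\sum_n(h(X_{n+1})-h(X_n))^2\le2g(o,o)\mathcal E(h)<\infty,$$
so the martingale $h(X_n)$ would be bounded in $L^2$. But it has mean $1$, and it tends to $0$ almost surely because $\Xi\neq\pi(h)$ almost surely.

For finite $A\subset V$ with hitting time $\tau$, let $h_A(x)=E_x[h(X_\tau);\tau<\infty]$. Then $h_A\le h$, with equality on $A$. Moreover $h_A=\sum_{w\in A}g(\cdot,w)\mu(w)$ for some $\mu\ge0$, and $\mathcal E(h_A)=\sum_{w\in A}\mu(w)h(w)$.

Since $h_A=h$ on $A$ and $\mathcal E(h)=\infty$, we can choose $A$ with $\mathcal E(h_A)>L$. Now
$$h(y)/g(o,y)\ge h_A(y)/g(o,y)=\sum_{w\in A}\mu(w)K_y(w),$$
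and the last sum exceeds $L$ when $K_y$ is close to $h$ on $A$. ∎

**Lemma 5.5.** *Let $\xi$ be exceptional.*

*(a) Fix $x\in V$. For every regular $\eta$ close enough to $\xi$ on the $+$ side, $F_\xi(y)\ge F_\xi(x)$ for all vertices $y$ close enough to $\eta$. The same holds on the $-$ side with the inequality reversed.*

*(b) $F_\xi$ is not constant.*

*Proof.* Write $h^\pm=h_\xi^\pm$ and $R_y(h)=h(y)/h(x)$. Fix a regular point $\zeta$. We claim that for regular $\eta$ close to $\xi$ on the $+$ side, and then for $y$ close to $\eta$,
$$R_y(h_\eta)>R_y(h^+)>R_y(h_\zeta).\tag{5.3}$$

By (5.1), $h_\zeta\le Cg(o,\cdot)$ near $\xi$. Apply Lemma 5.4 to $h^+$ with $L=Ch^+(x)/h_\zeta(x)$. If $\eta$ is close to $\xi$ then $h_\eta\in\mathcal U$, so $K_y\in\mathcal U$ for $y$ close to $\eta$. This gives the second inequality.

Now fix $\eta$. As $y\to\eta$, the ratio $h^+(y)/g(o,y)$ stays bounded by (5.1), while $h_\eta(y)/g(o,y)\to\infty$ by Lemma 5.4. This gives the first inequality.

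Fix $y$ satisfying (5.3). We can choose regular points $\eta^\pm$ on the two sides of $\xi$ with $R_y(h_{\eta^\pm})$ arbitrarily close to $R_y(h^\pm)$, and with $\eta,\eta^+,\xi,\eta^-,\zeta$ in cyclic order.

(a) If $R_y(h^-)>R_y(h^+)$, then $\eta,\eta^+,\eta^-,\zeta$ alternate about a level slightly above $R_y(h^+)$. This contradicts Lemma 5.2. So $R_y(h^-)\le R_y(h^+)$, which says that $F_\xi(y)\ge F_\xi(x)$. The $-$ side is symmetric.

(b) Suppose $F_\xi$ is constant, so that $h^+=h^-$. Let $h\in M_{\min}(\xi)$.

* If $R_y(h)>R_y(h^+)$, then $\eta,\eta^+,\xi,\zeta$ alternate about a level slightly above $R_y(h^+)$.
* If $R_y(h)<R_y(h^+)$, then $\eta,\xi,\eta^-,\zeta$ alternate about a level slightly below $R_y(h^+)$.

Hence $h(x)/h^+(x)=h(y)/h^+(y)$. The same $y$ can be used for any two given vertices $x$, so $h=h^+$. Then $\xi$ is regular, a contradiction. ∎

## 6. Level lines and the proof of Theorem B

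Let $\xi$ be exceptional, and let $t\in\mathbb R$ not be a value of $F_\xi$. An edge is *crossing* if $F_\xi-t$ has opposite signs at its ends. A triangle has zero or two crossing sides, and in the second case we call it *mixed*.

A *triple* $(e,\xi,t)$ consists of such $\xi$ and $t$ together with a directed crossing edge $e$. We write $e^-$ for the tail of $e$.

A triple determines a *level line* $(e_j)_{j\in\mathbb Z}$ with $e_0=e$. Here $e_{j+1}$ is the other crossing side of the triangle to the left of $e_j$, directed so that $F_\xi-t$ has the same sign at both tails. That triangle lies to the right of $e_{j+1}$, so the rule is invertible. Reversing $e$ reverses the line. We use two observations.

* A directed edge has only two possible predecessors, whatever $\xi$ and $t$ are.
* The $e_j$ are distinct. Otherwise they would form a dual cycle around a finite set of vertices. The harmonic function $h_\xi^+-\exp(t)\,h_\xi^-$ would have one sign at all inner endpoints and the other sign at all outer endpoints, contrary to the maximum principle.

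Call a triple *admissible* if the points $z(e_j^-)$, $j\le0$, do not accumulate at $\xi$.

**Lemma 6.1.** *If $\xi$ is exceptional, the set of $t$ for which some $(e,\xi,t)$ is admissible has positive Lebesgue measure.*

*Proof.* By Lemma 5.5 there are numbers $t_1<t_2$ and distinct points $\eta,\eta'\neq\xi$ such that $F_\xi\ge t_2$ near $\eta$ and $F_\xi\le t_1$ near $\eta'$. Take $t\in(t_1,t_2)$ that is not a value of $F_\xi$. Then the chord $\sigma$ from $\eta$ to $\eta'$ meets only finitely many mixed triangles.

Let $S$ be the component of $\mathbb D\setminus\sigma$ whose closure does not contain $\xi$. For $r$ near $1$, the arc $S\cap\{|\zeta|=r\}$ joins a triangle on which $F_\xi>t$ to one on which $F_\xi<t$. So it meets a mixed triangle. Hence infinitely many mixed triangles meet $S$.

View level lines as chains of triangles. If one of them meets $S$ but not $\sigma$, it lies in $S$. Otherwise one of the finitely many lines meeting $\sigma$ has infinitely many triangles meeting $S$, so one of its two ends eventually stays in $S$. In either case a suitable orientation gives an admissible triple. ∎

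For $b\in V$ and $\delta>0$, let $\Phi(b,\delta)$ be the least nonnegative constant such that
$$g(x,y)\le\Phi(b,\delta)\,\frac{g(x,b)g(b,y)}{g(b,b)}\qquad\text{whenever }d_{z(b)}(z(x),z(y))\ge\delta .$$
It is finite by A(3), and it does not depend on the choice of packing. Call a triple $(e,\xi,t)$ *$(\delta,N)$-good* if, with $b=e^-$,
$$\lambda(e)\le N,\qquad\Phi(b,\delta)\le N,\qquad d_{z(b)}(z(e_j^-),\xi)\ge2\delta\ \text{ for all }j\le0 .$$
Every admissible triple is $(\delta,N)$-good for some rational $\delta>0$ and some integer $N$.

The next step is Ancona's argument [An] that factorization at infinitely many points implies uniqueness.

**Lemma 6.2.** *For any triple and any $\delta,N$, only finitely many of the triples $(e_j,\xi,t)$ with $j\ge0$ are $(\delta,N)$-good.*

*Proof.* Suppose not, and let $x=e_0^-$. Then there are distinct vertices $b_k$ with $\Phi(b_k,\delta)\le N$ and $d_{z(b_k)}(z(x),\xi)\ge2\delta$.

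Let $h\in M_{\min}(\xi)$ and $w\in V$. Letting $K_y\to h$ in the definition of $\Phi$, and using (2.1), we get
$$h(x)\le N\frac{g(x,b_k)}{g(b_k,b_k)}h(b_k),\qquad h(w)\ge\frac{g(w,b_k)}{g(b_k,b_k)}h(b_k).$$
Hence $g(w,b_k)/g(x,b_k)\le Nh(w)/h(x)$.

Along a subsequence, the left side converges to a positive harmonic function of $w$ that does not depend on $h$. By minimality, every $h\in M_{\min}(\xi)$ is proportional to this limit. So $\xi$ is regular, a contradiction. ∎

Call a triple *$(\delta,N)$-terminal* if it is $(\delta,N)$-good and no $(e_j,\xi,t)$ with $j\ge1$ is. Put
$$m(e)=\sum_\xi\operatorname{Leb}\{t:(e,\xi,t)\text{ is }(\delta,N)\text{-terminal}\}.$$
By Lemmas 6.1 and 6.2 and countable additivity, **if an exceptional point exists, then $m(e)>0$ for some directed edge $e$, some rational $\delta$ and some integer $N$.**

**Lemma 6.3.** *Assume (1.1), and fix $\delta$ and $N$. Almost surely $m(e)=0$ for all $e$.*

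*Proof.* For $j\ge0$ and directed edges $e,e'$, define
$$m_j(e,e')=\sum_\xi\operatorname{Leb}\{t:(e,\xi,t)\text{ is terminal and }e_j=e'\},\qquad n_j(e')=\sum_em_j(e,e').$$
These quantities do not depend on the packing. They do not depend on $o$, because Lebesgue measure is translation invariant.

They are also Borel. Indeed, normalise the packing at $e$. The condition that $K_y$ has no limit as $y\to\xi$ is Borel in the network and $\xi$. It has countable sections, so the Lusin–Novikov theorem enumerates the exceptional points measurably. Finally, $h_\xi^\pm$ are limits of Lebesgue averages of $h_\eta$ over one-sided arcs.

We have $\sum_{e'}m_j(e,e')=m(e)$. So mass transport between tails gives
$$\alpha:=\mathbb E\sum_{e^-=\rho}m(e)=\mathbb E\sum_{e^-=\rho}n_j(e)\qquad\text{for every }j\ge0.\tag{6.1}$$

We bound $n_j$ in two ways. First, $m(e)\le\lambda(e)\mathbf 1\{\lambda(e)\le N\}\le N$, and a directed edge has at most $2^j$ possible $j$-th predecessors. Hence $n_j\le2^jN$. Second, an oriented level line has at most one terminal triple. Hence $\sum_jn_j(e)\le\lambda(e)$.

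Sum (6.1) over $0\le j<J$ and put $T=2^JN$. By these two bounds, (5.2) and mass transport,
$$J\alpha\le\mathbb E\sum_{v\sim\rho}\min\{\lambda(\rho v),T\}\le4\,\mathbb E\big[\deg(\rho)\min\{\log c(\rho),T\}\big]\le4\int_0^T\mathbb E\big[c(\rho);\ \log c(\rho)>s\big]\,ds .$$
By (1.1) the integrand is $o(1/s)$. So the right side is $o(\log T)=o(J)$, and $\alpha=0$. ∎

**Proof of Theorem B.** By Lemma 6.3 and the statement preceding it, almost surely every boundary point is regular. So $\pi$ is a continuous bijection between compact metrizable spaces, hence a homeomorphism. The other assertions follow from (5.1), Lemmas 4.2 and 5.1, and (M2). ∎

## 7. The counterexample

Put $\kappa=8400$ and $\Delta_n=\kappa^{2^n-1}$ for $n\ge1$. Then $\Delta_{n+1}=\kappa\Delta_n^2$, and every $\Delta_n$ is divisible by $42$.

### 7.1 Construction

**A half-plane.** The canopy tree is the local limit of uniformly rooted complete binary trees. Its leaves have level $1$, every node has a parent, and each node of level $n\ge2$ has a left and a right child. It is unimodular, and its root has level $n$ with probability $2^{-n}$.

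For each node take a pentagon with vertices $u,a,m,b,v$ in cyclic order, cut into the triangles $uam$, $umv$ and $mbv$. Call $(u,v)$ its *top side*. Glue the top side of the left child to $(a,m)$, and that of the right child to $(m,b)$. Say that $a,m,b$ are *born* in this pentagon.

Call the resulting complex $H$. It is an increasing union of triangulated polygons. It is simply connected, its interior is connected, and its boundary is a bi-infinite simple path through all its vertices.

Each vertex $x$ is born in exactly one pentagon. It lies in $n_x\in\{1,3,7\}$ triangles and so has at most $8$ neighbours in $H$. For a pentagon of level $n$, prescribe
$$\deg a=\deg b=\Delta_n,\qquad\deg m=\Delta_n^2 .$$
Then $k_x=\deg(x)/(2n_x)$ is an integer, and $k_x\ge2$.

**Reflection.** We use the basic construction for Coxeter groups [Da, Chapter 5]. Let $W$ be generated by involutions $s_e$, one for each boundary edge of $H$, with the relations $(s_es_{e'})^{k_x}=1$ when $e$ and $e'$ meet at $x$. As in any Coxeter group, $s_es_{e'}$ has order exactly $k_x$.

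In $W\times H$, glue copy $w$ to copy $ws_e$ along $e$. Exactly $2k_x$ copies fit around each copy of $x$. The result is a connected, noncompact triangulated surface without boundary, with the prescribed degrees. Let $G$ be its universal cover. It is a triangulation of the plane.

The complex $H$ lifts to a subcomplex of $G$, which we again call $H$. The group $\Gamma$ of lifts of elements of $W$ acts freely on the triangles of $G$. Each orbit contains exactly one triangle of $H$.

**Simplicity.** Suppose a simple cycle of length $\ell$ in $G$ encloses $I$ vertices. By Euler's formula it encloses $2I+\ell-2$ triangles. Let $t(x)$ be the number of enclosed corners at a vertex $x$ of the cycle. All degrees are at least $6$, so counting corners gives
$$\sum_{x\in\text{cycle}}t(x)\le3\ell-6.\tag{7.1}$$
In particular $\ell\ge3$, so $G$ is simple.

**Unimodularity.** Give $G$ a uniformly random orientation. Root it at a uniform triangle of the root pentagon. Let $f$ be a transport between triangles of $G$. After averaging over the two orientations, $f$ is $\Gamma$-invariant. For triangles $\sigma,\sigma'$ of $H$, put
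$$\hat f(\sigma,\sigma')=\sum_{\gamma\in\Gamma}f(\sigma,\gamma\sigma')=\sum_{\gamma\in\Gamma}f(\gamma\sigma,\sigma').$$
The root triangle sends and receives the same masses under $\hat f$ in $H$ as under $f$ in $G$. So the mass transport principle for the canopy tree yields the one for triangles of $G$.

Now let $\rho$ be a uniform corner of the root triangle, and call the resulting law $\mathbb Q$. Let $\mathbb P$ be $\mathbb Q$ biased by $1/\deg\rho$. Given a vertex transport $f$, apply the principle for triangles to
$$(\sigma,\sigma')\mapsto\sum_{x\in\sigma,\,y\in\sigma'}\frac{f(x,y)}{\deg x\,\deg y}.$$
This shows that $\mathbb P$ is unimodular.

**Degree tails.** We have $\mathbb E[\deg\rho]=1/\mathbb E_{\mathbb Q}[1/\deg\rho]<\infty$. The vertices of a pentagon of level $n$ have degree at most $\Delta_{n+1}^2\le\kappa^{2^{n+2}}$. Therefore
$$\frac{\mathbb E[\deg\rho;\ \deg\rho>k]}{\mathbb E[\deg\rho]}=\mathbb Q(\deg\rho>k)\le\sum_{n:\ 2^{n+2}>\log k/\log\kappa}2^{-n}\le\frac{8\log\kappa}{\log k}.$$

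An ergodic unimodular plane triangulation with mean degree above $6$ is CP hyperbolic [AHNR, Theorem 1.1]. This applies to every ergodic component of $\mathbb P$, since all degrees are at least $\kappa$. So Theorem A applies to $G$.

### 7.2 Excursions outside $H$

**Lemma 7.1.** *Let $x\ne y$ be vertices of $H$, and let $f=g(\cdot,y)$. With $C_0=6000$,*
$$\deg(x)f(x)\le C_0\max\{f(w):xw\text{ is an edge of }H\}.$$

*Proof.* We first show that $\|P\|\le1/4$ on $\ell^2(V,\deg)$. Every finite simple planar graph can be oriented with out-degrees at most $5$. Do this on the support of a finitely supported function $\phi$. Then
$$2\sum_{uv\in E}|\phi(u)\phi(v)|\le\sum_{u\to v}\Big(8\phi(u)^2+\frac{\phi(v)^2}8\Big)\le\sum_v\Big(40+\frac{\deg v}8\Big)\phi(v)^2\le\frac14\sum_v\deg(v)\phi(v)^2 .$$
Consequently $p_n(x',w')/\deg w'\le4^{-n}$ for all $x',w'$. Also, the walk returns to its starting point with probability at most $1/3$.

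An *excursion* is a path between two distinct vertices of $H$ that has no intermediate vertex in $H$ and is not a single edge of $H$. Let $J(x,w)$ be $\deg x$ times the probability that the walk from $x$ begins with an excursion to $w$. Let $M$ be the maximum in the statement. Stopping the walk at its first return to $H$ gives
$$\tfrac23\deg(x)f(x)\le8M+\sum_{w\ne x}J(x,w)f(w).\tag{7.2}$$

List the boundary of $H$ as $(x_i)_{i\in\mathbb Z}$ with $x_0=x$. Consider an excursion of length $\ell$ from $x$ to $x_k$, where $k\ge1$. Erase its loops, which preserves its first and last edges. Close it up with the boundary path $x_0,\dots,x_k$ to obtain a simple cycle of length at most $\ell+k$.

The interior of $H$ is connected, unbounded and disjoint from this cycle, so it lies outside the cycle. Hence $t(x_i)\ge\deg x_i-7$ for $0<i<k$. By (7.1),
$$t(x_0)+t(x_k)+\sum_{0<i<k}(\deg x_i-10)\le3\ell-3 .$$
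It follows that $\ell\ge2$ and that $\ell\ge\ell_k:=\frac14\sum_{0<i<k}\deg x_i$.

The number $t(x_0)$ determines the first edge of the excursion, and $t(x_k)$ determines the last. So there are at most $3\ell$ choices for each, and
$$J(x,x_k)\le\sum_{\ell\ge\max(2,\ell_k)}(3\ell)^2\,4^{-(\ell-2)}\le144\cdot2^{-\ell_k}\sum_{\ell\ge1}\ell^22^{-\ell}=864\cdot2^{-\ell_k}.$$

By (2.1), $f(x_k)\le M\prod_{0<i<k}\deg x_i$. Since $d\,2^{-d/4}\le1/2$ for $d\ge\kappa$, we get
$$J(x,x_k)f(x_k)\le864\cdot2^{-(k-1)}M.$$
The same bound holds for $x_{-k}$. So the right side of (7.2) is at most $3464M$, and the lemma follows. ∎

### 7.3 Proof of Theorem C

Let $\Pi_1$ be a pentagon of level $1$, and let $\Pi_{n+1}$ be the parent of $\Pi_n$. Let $(u_n,v_n)$ be the top side of $\Pi_n$. Fix $N$ and put $f=g(\cdot,v_N)$. We prove by downward induction that
$$f(v_n)\ge\Delta_n^2\,f(u_n)\qquad(1\le n\le N).\tag{7.3}$$

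*Base case.* The function $f$ is largest at $v_N$. The vertex $u_N$ is born in $\Pi_{N+1}$, so $\deg u_N\ge\kappa\Delta_N^2$. Since $\kappa>C_0$, Lemma 7.1 at $u_N$ gives (7.3) for $n=N$.

*Inductive step.* Assume (7.3) for some $n\ge2$. Write $u,a,m,b,v$ for the vertices of $\Pi_n$, and put $\Delta=\Delta_n$.

By Lemma 7.1, every vertex of $H$ other than $v_N$ has a neighbour in $H$ at which $f$ is strictly larger. We apply this maximum principle to two finite sets, neither of which contains $v_N$.

* Take the vertices born in $\Pi_n$ or its descendants. Their only outside neighbours in $H$ are $u$ and $v$. So $f\le\max\{f(u),f(v)\}=f(v)$ on this set.
* Take $a$ together with the vertices born in the left child or its descendants. Their only outside neighbours in $H$ are $u$ and $m$. By (2.1) and (7.3), $f(m)\ge f(v)/\Delta^2\ge f(u)$. So $f\le f(m)$ on this set.

Lemma 7.1 at $m$ and at $a$, and (2.1) at $b$, now give
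$$f(m)\le\frac{C_0f(v)}{\Delta^2},\qquad f(a)\le\frac{C_0f(m)}{\Delta},\qquad f(b)\ge\frac{f(v)}\Delta .$$
So both $f(m)/f(a)$ and $f(b)/f(m)$ are at least $\Delta_n/C_0\ge\Delta_{n-1}^2$. The pair $(u_{n-1},v_{n-1})$ is $(a,m)$ or $(m,b)$, so (7.3) holds for $n-1$.

*Conclusion.* Take $n=1$, and repeat the argument with left and right exchanged. For every $N$,
$$\frac{K_{v_N}(v_1)}{K_{v_N}(u_1)}\ge\kappa^2,\qquad\frac{K_{u_N}(v_1)}{K_{u_N}(u_1)}\le\kappa^{-2}.$$
The vertices $u_N$ and $v_N$ are adjacent and leave every finite set. Along a subsequence they therefore converge to the same point $\xi\in\partial\mathbb D$. Along a further subsequence $K_{u_N}$ and $K_{v_N}$ converge, and the limits are different elements of $M(\xi)$. By Lemma 5.1, $M_{\min}(\xi)$ has at least two elements. ∎
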